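\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,hyperref}

\newtheorem{d1}{Definition}
\newtheorem{t1}{Theorem}
\newtheorem{l1}{Lemma}
\newtheorem{p1}{Proposition}
\newtheorem*{r1}{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ls}{\lesssim}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Phigh}{P_{\mathrm{hi}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Radiation damping in the energy space]{Radiation damping in the energy space for quadratic Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

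\begin{abstract}
We study small solutions of
\[ (\Box+V(x)+m^2)u=f(u),\qquad f(u)=O(u^2), \]
in two and three space dimensions, where the linear operator may have any finite number of internal modes. Under a Fermi golden rule, every solution which is small in $H^1\times L^2$ is shown to scatter to a free wave. The data need no decay or symmetry, and the internal frequencies may be resonant with each other. For one mode and compactly supported $V$, the golden rule is verified for every $f$ with $f''(0)\neq0$ and all but countably many masses. The proof combines the non-resonance of the free equation, exploited in $V^2$ based spaces, with local smoothing and a lower bound for the radiated energy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

A basic question about the long time behavior of real solutions of
\begin{equation}\label{nlkg}
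\begin{aligned}
(\Box+V(x)+m^2)u&=f(u),\qquad (t,x)\in\R\times\R^n,\\
(u,\partial_tu)(0)&=(u_0,u_1)
\end{aligned}
\end{equation}
concerns the fate of the bound states. Here $\Box=\partial_t^2-\Delta$, $m>0$, the potential $V$ is localized, and $f(0)=f'(0)=0$. Each eigenvalue $\omega^2\in(0,m^2)$ of $A=-\Delta+V+m^2$ gives a localized, time periodic solution of the linear equation, called an \textit{internal mode}. The nonlinearity generates harmonics of $\omega$, and those above $m$ can propagate to infinity. One therefore expects that the modes are slowly drained and that all small solutions scatter.

The nondegeneracy condition behind this mechanism, the nonlinear \textit{Fermi golden rule}, goes back to Sigal \cite{Si}. Soffer and Weinstein \cite{SW} proved the decay for $n=3$, a cubic nonlinearity, one mode with $3\omega>m$, and localized data. Bambusi and Cuccagna \cite{BC} proved scattering for all small data in the energy space $H^1\times L^2$. They allow any number of modes,\footnote{multiple eigenvalues are allowed there, but integer relations between distinct frequencies are excluded up to a certain order} again with $n=3$ and $f(u)=O(u^3)$. Decay rates for localized data in that setting are due to Lei, Liu and Yang \cite{LLY}.

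The restriction to cubic terms is a serious one, since the expansion of a field theory around an equilibrium usually starts with a quadratic term. In the energy space, Strichartz estimates handle a power $u^p$ only for $p\geq1+\frac4n$, and this excludes $p=2$ when $n\leq3$. For $V=0$ and localized data, the quadratic term was overcome by Klainerman \cite{Kl} and Shatah \cite{Sh} for $n=3$, and by Ozawa, Tsutaya and Tsutsumi \cite{OTT} for $n=2$. Data without decay were considered by Delort and Fang \cite{DF}; see also \cite{HY}. Schottdorf \cite{Sc} obtained scattering at low regularity from the following observation. Three free waves are never resonant, so one factor in any quadratic interaction is far from the characteristic surface. In $U^2$ and $V^2$ spaces this factor is square integrable in space-time.

A potential destroys the conservation of momentum on which the non-resonance rests. Moreover, the internal modes decay slowly and keep feeding the radiation. The quadratic problem was first solved by L\'eger and Pusateri \cite{LP}, for $n=3$ and one mode with $2\omega>m$, with data in weighted Sobolev spaces of high order. They also obtain decay rates. In one dimension, virial arguments give decay of the local energy \cite{KMM,CMS}, but not scattering. As far as we know, scattering in the energy space has remained open for quadratic $f$ in dimensions two and three, even for one mode.

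We prove it here for any number of modes. Throughout, $n\in\{2,3\}$ and we assume the following.
\begin{enumerate}
\item[(H1)] $V$ is a real Schwartz function, $A$ is strictly positive, and zero is a regular point\footnote{that is, $\cH\psi=0$ has no nonzero solution which is bounded ($n=2$) or tends to zero at infinity ($n=3$)} of $\cH=-\Delta+V$.
\item[(H2)] $f\in C^\infty(\R,\R)$, $f(0)=f'(0)=0$, and $|f''(u)|\ls1+|u|^{p-2}$, where $p=5$ if $n=3$ and $p\geq3$ is arbitrary if $n=2$.
\end{enumerate}
Then $A$ has finitely many eigenvalues $\omega_1^2\leq\dots\leq\omega_J^2$, with $0<\omega_j<m$ and real orthonormal Schwartz eigenfunctions $\varphi_j$. We denote by $P_d$ the projection onto their span and put $P_c=1-P_d$. We exclude harmonics at the threshold:
\begin{enumerate}
\item[(H3)] $\mu\cdot\omega\neq m$ for all $\mu\in\N_0^J$.
\end{enumerate}
The first harmonics to radiate are indexed by the finite set
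\[ \cM=\{\mu\in\N_0^J:\ \mu\cdot\omega>m,\ \ \mu\cdot\omega-\omega_j<m\text{ whenever }\mu_j\geq1\}. \]
To each $\mu\in\cM$ we attach in Appendix \ref{secprofile} a Schwartz function $G_\mu$, the source of the harmonic $\mu\cdot\omega$. If no $\omega_j$ is a sum of two or more internal frequencies, it is given by the recursion
\begin{equation}\label{recursion}
\Phi_{e_j}=\varphi_j,\qquad G_\mu=[z^\mu]\,f\Big(\sum_{0<|\nu|<|\mu|}z^\nu\Phi_\nu\Big),\qquad \Phi_\mu=\big(A-(\mu\cdot\omega)^2\big)^{-1}G_\mu .
\end{equation}
Here $[z^\mu]$ denotes a Taylor coefficient, and the last formula is used for $|\mu|\geq2$ and $\mu\cdot\omega<m$, the other $\Phi_\mu$ being zero. For $\lambda>m$ let
\[ \Gamma_\lambda(G)=\frac{2\lambda}{\pi}\Im\big\langle(A-\lambda^2-i0)^{-1}G,G\big\rangle\geq0 \]
be the density at $\lambda$ of the spectral measure of $\sqrt A$. The golden rule reads
\begin{enumerate}
\item[(H4)] $\displaystyle\sum_{\lambda>m}\Gamma_\lambda\Big(\sum_{\mu\in\cM,\ \mu\cdot\omega=\lambda}z^\mu G_\mu\Big)\gtrsim\sum_{\mu\in\cM}|z^\mu|^2$ for all small $z\in\C^J$.
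\end{enumerate}
If the numbers $\mu\cdot\omega$, $\mu\in\cM$, are distinct, this holds as soon as $\Gamma_{\mu\cdot\omega}(G_\mu)>0$ for each $\mu\in\cM$. For $J=0$, (H3) and (H4) are void.

\begin{t1}\label{mainthm}
Let $n\in\{2,3\}$ and assume \textup{(H1)--(H4)}. There is $\eps_0>0$ such that, whenever
\[ \eps:=\|(u_0,u_1)\|_{H^1\times L^2}\leq\eps_0, \]
the solution of \eqref{nlkg} is global, and there are finite energy solutions $u_\pm$ of $(\Box+m^2)u_\pm=0$ with
\[ \lim_{t\to\pm\infty}\big\|(u,\partial_tu)(t)-(u_\pm,\partial_tu_\pm)(t)\big\|_{H^1\times L^2}=0 . \]
If $J\geq1$ and $k$ is the least integer with $k\omega_1>m$, then in addition
\begin{equation}\label{modedecay}
\int_\R\|P_d(u,\partial_tu)(t)\|_{H^1\times L^2}^{2k}\,dt\ls\eps^2 .
\end{equation}
\end{t1}

For a single mode, it does not matter at which order the radiation first appears.

\begin{t1}\label{thmalt}
Let $J=1$ and assume \textup{(H1)--(H3)}. Then exactly one of the following holds.
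\begin{enumerate}[(a)]
\item The conclusions of Theorem \ref{mainthm} hold, with some integer $k$ in \eqref{modedecay}.
\item For every $\ell$ and all sufficiently small $\eps>0$, there is a solution with
\[ \|P_d(u,\partial_tu)(t)\|_{H^1\times L^2}\sim_\ell\eps,\qquad\|P_c(u,\partial_tu)(t)\|_{H^1\times L^2}\ls_\ell\eps^2 \]
for $0\leq t\leq\eps^{-\ell}$.
\end{enumerate}
\end{t1}

The last result shows that (H3) and (H4) are typical.

\begin{t1}\label{thmgeneric}
Let $V\in C_c^\infty$ be real, let zero be a regular point of $\cH$, and let the negative eigenvalues of $\cH$ be simple. Let $f$ satisfy \textup{(H2)}, and consider masses $m$ for which $A>0$.
\begin{enumerate}[(i)]
\item If $J=1$ and $f''(0)\neq0$, then \textup{(H3)} and \textup{(H4)} hold for all but countably many $m$.
\item Let $J\geq1$, and let $m$ lie outside a countable set depending only on $V$. Then \textup{(H3)} holds, and \textup{(H4)} holds provided each $f^{(l)}(0)$, $2\leq l\leq k$, avoids a finite set determined by $V$, $m$ and the lower derivatives of $f$ at $0$. If $2\omega_1>m$, it suffices that $f''(0)\neq0$.
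\end{enumerate}
\end{t1}

In particular, part (i) gives scattering for $f(u)=u^2$ with modes of arbitrarily low frequency. We do not obtain pointwise decay rates as in \cite{SW,LLY,LP}, and we do not treat the threshold cases excluded by (H1) and (H3).

Three ideas enter the proof. The first is the modulation argument of \cite{Sc}. We apply it with the \textit{free} modulation, regarding the potential as a forcing term controlled by local smoothing, in the spirit of \cite{RoS}. The second is a refined profile for the internal modes, as introduced by Cuccagna and Maeda \cite{CM,CMS}. The third replaces the Hamiltonian normal form of \cite{BC}: by Plancherel's theorem, the energy radiated up to time $T$ bounds the $L^2(0,T)$ norm of the sources, and this energy is at most $O(\eps^2)$. A related use of the energy bound to control a time spectrum appears in \cite{KK}. This step needs no arithmetic condition on the $\omega_j$.

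Theorem \ref{mainthm} is proved in Section \ref{secmain}, and the other two theorems in Section \ref{secgolden}.

\section{Definitions and preliminaries}

\subsection*{Notation}
We put $B=\sqrt A$ and $B_0=\sqrt{m^2-\Delta}$. The spaces $L^2_s$ and $H^1_s$ carry the norms $\|\jb x^sg\|_{L^2}$ and $\|\jb x^sg\|_{H^1}$, and $\sigma$ is a large fixed number. Mixed norms $L^qL^r$ have the time variable outside. A function given on a bounded time interval $[t_0,t_1]$ is extended by zero outside $[t_0,t_1)$ before its norm is taken.

Frequencies $N,L,H$ run through $1,2,4,\dots$, and $P_N$ are the usual smooth Littlewood-Paley projections. The symbol of $P_1$ is supported in $|\xi|\leq2$, and that of $P_N$, $N\geq2$, in $N/2\leq|\xi|\leq2N$. The multiplier $\Phigh$ has symbol $\mathbf 1_{\{|\xi|\geq1\}}$, so $P_N=P_N\Phigh$ for $N\geq2$. Fix a Schwartz function $\rho$ on $\R$ with $\int\rho=1$ and $\hat\rho$ supported in $[-1,1]$. The modulation projections and time differences always refer to the free flow:
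\begin{gather*}
Q_{\leq d}\,y=e^{-itB_0}\big(d\rho(d\,\cdot)*_te^{itB_0}y\big),\qquad Q_{>d}=1-Q_{\leq d},\\
\Delta_hy(t)=e^{i(t+h)B_0}y(t+h)-e^{itB_0}y(t).
\end{gather*}

\subsection*{$U^2$ and $V^2$ spaces}
Let $\cB$ be either $B_0$ acting on $L^2$, or $B$ acting on $P_cL^2$. For right-continuous $y$ tending to zero at $-\infty$, put $\tilde y=e^{it\cB}y$ and
\[ \|y\|_{V^2_\cB}=\sup_t\|y(t)\|_{L^2}+\sup_{t_0<\dots<t_K}\Big(\sum_j\|\tilde y(t_j)-\tilde y(t_{j-1})\|_{L^2}^2\Big)^{\frac12}. \]
A $U^q_\cB$ \textit{atom} is a function $\sum_j\mathbf 1_{[t_{j-1},t_j)}e^{-it\cB}g_j$ with $\sum_j\|g_j\|_{L^2}^q\leq1$. The following facts are standard; see \cite[Section 2]{HHK}.

\begin{p1}\label{propuv}
\begin{enumerate}[(i)]
\item Suppose that $\|e^{-it\cB}g\|_{L^qE}\ls\|g\|_{L^2}$ for a Banach space $E$ and some $q\in[2,\infty)$. Then $U^2_\cB$ atoms are bounded in $L^qE$. If $q>2$, then $\|y\|_{L^qE}\ls\|y\|_{V^2_\cB}$.
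\item If $(i\partial_t-\cB)y=g\in L^1(I,L^2)$ on a compact interval $I$, and $t_*\in I$, then
\[ \|y\|_{V^2_\cB}\ls\|y(t_*)\|_{L^2}+\sup_v\Big|\int_I\langle g,v\rangle\,dt\Big|, \]
where $v$ runs through the $U^2_\cB$ atoms supported in $I$.
\item $Q_{\leq d}$ is uniformly bounded on $V^2_{B_0}$, and
\[ \|\Delta_hy\|_{L^2L^2}\ls|h|^{\frac12}\|y\|_{V^2_{B_0}},\qquad\|Q_{>d}\,y\|_{L^2L^2}\ls d^{-\frac12}\|y\|_{V^2_{B_0}}. \]
\end{enumerate}
\end{p1}

\subsection*{Function spaces}
For $n=2$ the free flow has no local smoothing at frequency zero. For this reason we ask for the free $V^2$ norm only at high frequencies.

\begin{d1}
We set
\begin{align*}
\|y\|_S&=\|y\|_{L^\infty L^2}+\|\Phigh y\|_{V^2_{B_0}}+\|P_1y\|_{L^3L^6}+\sup_{0<h\leq1}h^{-\frac12}\|\Delta_hP_1y\|_{L^2L^2},\\
\|y\|_X&=\|y\|_{V^2_B}+\|y\|_{L^2L^2_{-\sigma}}+\|y\|_S .
\end{align*}
For $g$ on a compact interval $I$, let $\|g\|_\cN$ be the infimum of
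\[ \|g_1\|_{L^1L^2}+\|g_2\|_{L^2L^2_\sigma}+\|g_3\|_{L^2L^2}+\sup_{\|v\|_S\leq1}\Big|\int_I\langle g_3,v\rangle\,dt\Big| \]
over all decompositions $g=g_1+g_2+g_3$. Here $v$ is supported in $I$.
\end{d1}

We call a function $v$ on $I$ \textit{admissible} if $\|v\|_S+\|v\|_{L^2L^2_{-\sigma}}\ls1$. For such $v$,
\begin{equation}\label{pairing}
\Big|\int_I\langle g,v\rangle\,dt\Big|\ls\|g\|_\cN .
\end{equation}

\subsection*{Profiles}
A monomial $z^\mu\bar z^\nu$ on $\C^J$ has \textit{frequency} $(\mu-\nu)\cdot\omega$. To a vector field $Z:\C^J\to\C^J$ we associate the derivation $\cZ=\sum_j(Z_j\partial_{z_j}+\bar Z_j\partial_{\bar z_j})$.

\begin{d1}\label{defprofile}
A \textit{profile} consists of
\begin{itemize}
\item a real polynomial $\Phi(z)=\sum_j(z_j+\bar z_j)\varphi_j+O(|z|^2)$ in $z,\bar z$ with Schwartz coefficients,
\item a polynomial vector field $Z_j=-i\omega_jz_j+O(|z|^2)$,
\item a finite family $w=(w_\alpha)$ of monomials of degree at least two, with frequencies $\lambda_\alpha$,
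\end{itemize}
such that the following hold for small $z$. First, $|w(z)|\gtrsim|z|^k$ for some integer $k$. Second,
\begin{align}
R:=f(\Phi)-A\Phi-\cZ^2\Phi&=\sum_\alpha w_\alpha G_\alpha+O(|z||w|)\quad\text{in }L^2_\sigma,\label{residual}\\
\cZ w&=-i\Lambda w+Kw+O(|z||w|).\label{wflow}
\end{align}
Here the $G_\alpha$ are Schwartz functions, $\Lambda=\operatorname{diag}(\lambda_\alpha)$, and $K$ is a nilpotent matrix commuting with $\Lambda$. The profile is \textit{radiating} if $q(w(z))\gtrsim|w(z)|^2$ for small $z$, where
\begin{equation}\label{defq}
q(v)=\sum_{\lambda>m}\Gamma_\lambda\Big(\sum_{\lambda_\alpha=\lambda}v_\alpha G_\alpha\Big).
\end{equation}
\end{d1}

\begin{p1}\label{propprofile}
Under \textup{(H1)--(H3)} there is a profile with $w=(z^\mu,\bar z^\mu)_{\mu\in\cM}$ and with $k$ as in Theorem \ref{mainthm}. The coefficient of $z^\mu$ in \eqref{residual} is $G_\mu$, so this profile is radiating under \textup{(H4)}.
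\end{p1}
\begin{proof} See Appendix \ref{secprofile}. \end{proof}

We will write the solution as $\Phi(z(t))$ plus a radiation term, encoded in a function $y(t)\in P_cL^2$. Sections \ref{seclinear} and \ref{sectri} provide the estimates which bound $\|y\|_X$ by the data and $\|w(z)\|_{L^2_t}$. The latter quantity is then bounded by the conserved energy.

\section{Smoothing and Strichartz estimates}\label{seclinear}

We use the following known results.

\begin{p1}\label{propknown}
Assume \textup{(H1)} and let $\sigma$ be large.
\begin{enumerate}[(i)]
\item For $\zeta\notin[0,\infty)$ we have $\|(\cH-\zeta)^{-1}P_c\|_{L^2_\sigma\to L^2_{-\sigma}}\ls\jb\zeta^{-\frac12}$. The boundary values on $(0,\infty)$ exist and are continuous in this norm.
\item The wave operators for $(\cH,-\Delta)$ exist, are complete, and are bounded on $L^r$ for $1<r<\infty$.
\item If $\frac1q+\frac1r=\frac12$ and $q>2$, then $\|e^{-itB_0}g\|_{L^qL^r}\ls\|g\|_{H^{2/q}}$.
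\end{enumerate}
\end{p1}
\begin{proof}
For (i), see \cite{Ag} for positive and large energies, and \cite{JK} ($n=3$) and \cite{JN,Schl} ($n=2$) for the threshold. For (ii), see \cite{Ag}, \cite{Y1} ($n=3$) and \cite{Y2,JY} ($n=2$). Part (iii) is the Strichartz estimate of Klein-Gordon type for $n=2$ and of wave type for $n=3$; see \cite[Section 3]{Sc}.
\end{proof}

For $\Re\tau>0$ we have $(B-\tau)^{-1}=2\tau(A-\tau^2)^{-1}+(B+\tau)^{-1}$. Hence $(B-\tau)^{-1}P_c:L^2_\sigma\to L^2_{-\sigma}$ is bounded uniformly for $\tau\notin\R$. By Kato's theory \cite{Ka}, any $P_cL^2$ valued solution of $(i\partial_t-B)y=P_cg$ on an interval $I$ obeys
\begin{equation}\label{kato}
\|y\|_{L^2L^2_{-\sigma}}\ls\|y(t_*)\|_{L^2}+\|g\|_{L^2L^2_\sigma},\qquad t_*\in I.
\end{equation}
The free group velocity is bounded below on $|\xi|\geq1$. Plancherel's theorem in $t$ and the trace lemma for spheres therefore give
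\begin{equation}\label{freekato}
\|e^{-itB_0}\Phigh g\|_{L^2L^2_{-\sigma}}\ls\|g\|_{L^2}.
\end{equation}
By (iii) and Sobolev's inequality, $B_0^{-1}e^{-itB_0}$ maps $L^2$ to $L^3L^6\cap L^pL^{2p}$. By (ii) and the intertwining property, so does $B^{-1}e^{-itB}P_c$. Proposition \ref{propuv}(i) yields
\begin{equation}\label{strichartz}
\|B^{-1}y\|_{L^3L^6}+\|B^{-1}y\|_{L^pL^{2p}}\ls\|y\|_{V^2_B}.
\end{equation}

\begin{l1}\label{lemweights}
The following operators are bounded:
\[ B-B_0:L^2_{-\sigma}\to L^2_\sigma,\qquad B^{-1}-B_0^{-1}:L^2_{-\sigma}\to H^1_\sigma,\qquad B^{-1}:L^2_{\pm\sigma}\to H^1_{\pm\sigma}. \]
\end{l1}
\begin{proof}
Conjugation with $\jb{\delta x}^{\pm\sigma}$ changes $A$ by a first order operator with coefficients $O(\delta)$. Taking $\delta$ small, we see that $(A+s)^{-1}$ has norm $O((1+s)^{-1})$ on $L^2_{\pm\sigma}$ for $s\geq0$. The same holds for $B_0^2$ in place of $A$. The formulas
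\[ B-B_0=\frac1\pi\int_0^\infty\sqrt s\,(A+s)^{-1}V(B_0^2+s)^{-1}ds,\qquad B^{-1}=\frac1\pi\int_0^\infty\frac{(A+s)^{-1}}{\sqrt s}\,ds \]
give the first claim and the boundedness of $B^{-1}$ on $L^2_{\pm\sigma}$. The rest follows from $B^{-1}-B_0^{-1}=B_0^{-1}(B_0-B)B^{-1}$, since $B_0^{-1}$ maps $L^2_{\pm\sigma}$ to $H^1_{\pm\sigma}$.
\end{proof}

\begin{p1}[Linear estimate]\label{proplinear}
Let $I=[t_0,t_1]$ and let $y\in C(I,P_cL^2)$ solve $(i\partial_t-B)y=P_cg$. Then, uniformly in $I$,
\[ \|y\|_X\ls\|y(t_0)\|_{L^2}+\|g\|_\cN . \]
\end{p1}
\begin{proof}
\textit{Step 1.} We first show that
\begin{equation}\label{compare}
\|y\|_S\ls\|y\|_{V^2_B}+\|y\|_{L^2L^2_{-\sigma}}+\|g\|_\cN .
\end{equation}
We have $(i\partial_t-B_0)y=g'$, where $g'=g-P_dg+(B-B_0)y$. Since $P_d$ maps $L^2$ to $L^2_\sigma$, Lemma \ref{lemweights} gives $\|g'\|_\cN\ls\|g\|_\cN+\|y\|_{L^2L^2_{-\sigma}}$.

If $v$ is a $U^2_{B_0}$ atom, then $\Phigh v$ is admissible, by \eqref{freekato}, Proposition \ref{propknown}(iii) and Proposition \ref{propuv}. So \eqref{pairing} and Proposition \ref{propuv}(ii) bound $\|\Phigh y\|_{V^2_{B_0}}$.

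If $t$ and $t+h$ both lie in $I$, then $\|\Delta_hy(t)\|_{L^2}\leq\int_t^{t+h}\|g'\|_{L^2}$. The remaining times at which $\Delta_hy\neq0$ have measure at most $2h$. For $h\leq1$ this gives
\[ h^{-\frac12}\|\Delta_hy\|_{L^2L^2}\ls\|y\|_{L^\infty L^2}+\|g'\|_{L^1L^2+L^2L^2}. \]

Finally, $P_1y=P_1B_0B^{-1}y+P_1(B-B_0)B^{-1}y$. The first term is bounded in $L^3L^6$ by \eqref{strichartz}. By Lemma \ref{lemweights} and Bernstein's inequality, the second is bounded by $\|y\|_{L^3L^2_{-\sigma}}\ls\|y\|_{L^2L^2_{-\sigma}}+\|y\|_{L^\infty L^2}$. This proves \eqref{compare}.

\textit{Step 2.} Let $g\in L^2L^2_\sigma$. By \eqref{kato}, $U^2_B$ atoms are bounded in $L^2L^2_{-\sigma}$. Proposition \ref{propuv}(ii), \eqref{kato} and \eqref{compare} then give
\begin{equation}\label{localforcing}
\|y\|_X\ls\|y(t_*)\|_{L^2}+\|g\|_{L^2L^2_\sigma},\qquad t_*\in I.
\end{equation}
For disjoint intervals $I_j$ we have $\|\sum_j\mathbf 1_{I_j}v_j\|_S^2\ls\sum_j\|\mathbf 1_{I_j}v_j\|_S^2$, because each value involves one term and each increment at most two. Applying \eqref{localforcing} with $g=0$ to each step, we conclude that $U^2_B$ atoms are admissible.

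\textit{Step 3.} Now let $g$ be general. By Step 2, \eqref{pairing} and Proposition \ref{propuv}(ii), we have the desired bound for $\|y\|_{V^2_B}$. Given $G$ with $\|G\|_{L^2L^2_\sigma}\leq1$, solve $(i\partial_t-B)v=P_cG$ with $v(t_1)=0$. By \eqref{localforcing}, $v$ is admissible, and integration by parts gives
\[ \Big|\int_I\langle y,G\rangle\,dt\Big|\leq|\langle y(t_0),v(t_0)\rangle|+\Big|\int_I\langle g,v\rangle\,dt\Big|\ls\|y(t_0)\|_{L^2}+\|g\|_\cN . \]
This bounds $\|y\|_{L^2L^2_{-\sigma}}$, and \eqref{compare} completes the proof.
\end{proof}

\section{Trilinear estimates}\label{sectri}

The norm of $S$ does not involve the potential. We show here that it retains enough information to run the argument of \cite[Section 4]{Sc}.

\begin{p1}[Trilinear estimate]\label{proptri}
Let $y_1,y_2,y_3\in S$ vanish outside a bounded time interval. Then
\begin{equation}\label{trilinear}
\Big|\iint(B_0^{-1}y_1)(B_0^{-1}y_2)\,y_3\,dx\,dt\Big|\ls\|y_1\|_S\|y_2\|_S\|y_3\|_S ,
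\end{equation}
and the same holds with any of the factors conjugated. Consequently,
\begin{equation}\label{quadratic}
\big\|(B_0^{-1}\Re y)^2\big\|_\cN\ls\|y\|_S^2 .
\end{equation}
\end{p1}

The proof rests on the following bound from \cite{Sc}, where $E(\xi)=\sqrt{m^2+|\xi|^2}$.

\begin{l1}[Modulation bound]\label{lemmod}
If $\xi_1+\xi_2+\xi_3=0$, then for all choices of signs
\[ |{\pm}E(\xi_1)\pm E(\xi_2)\pm E(\xi_3)|\gtrsim\big(\min_jE(\xi_j)\big)^{-1}. \]
\end{l1}
\begin{proof}
It suffices to bound $D=E(\xi_1)+E(\xi_2)-E(\xi_3)$ from below when $|\xi_1|\leq|\xi_2|$. If $|\xi_3|\leq|\xi_1|$, then $D\geq m$. Otherwise we use
\[ \big(E(\xi_1)+E(\xi_2)\big)^2-E(\xi_3)^2\geq2E(\xi_2)\big(E(\xi_1)-|\xi_1|\big)\geq m^2\frac{E(\xi_2)}{E(\xi_1)} \]
and divide by $\sum_jE(\xi_j)\ls E(\xi_2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proptri}]
Fix a small constant $c>0$. Let $\|y\|_S\leq1$, $L\leq N$ and $d=c/L$. We claim that
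\begin{align}
\|Q_{>d}P_Ny\|_{L^2L^2}&\ls L^{\frac12},\label{b1}\\
\|P_Ny\|_{L^4L^4}+\|Q_{\leq d}P_Ny\|_{L^4L^4}&\ls N^{\frac12},\label{b2}\\
\|\mathfrak s[y]\|_{L^4_t}&\ls1,\qquad\mathfrak s[y](t):=\Big(\sum_NN^{-1}\|P_Ny(t)\|_{L^4}^2\Big)^{\frac12}.\label{b3}
\end{align}
For the frequencies $N\geq2$, these follow from Proposition \ref{propuv} and the $L^4L^4$ Strichartz estimate. For \eqref{b3} one first treats free solutions by Minkowski's inequality.

If $N=1$, then $d=c$, and \eqref{b1} follows from $\|\Delta_hP_1y\|_{L^2L^2}\ls1+|h|$. Interpolation between $L^3L^6$ and $L^\infty L^2$ bounds $P_1y$ in $L^4L^4$. Moreover $Q_{>c}P_1y$ is bounded in $L^2L^2$ and, by Bernstein's inequality, in $L^\infty L^\infty$. This proves the claim.

Now normalize $\|y_j\|_S=1$, and localize $y_j$ to frequency $N_j$. Let $L$ and $H$ be the smallest and the largest of the $N_j$. The two largest are comparable, and by symmetry we may take $N_1\leq N_2$. On a conjugated factor, modulation projections are applied before the conjugation.

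By Lemma \ref{lemmod}, the integral vanishes if all three factors carry $Q_{\leq d}$, where $d=c/L$. We split off the high modulation parts one after the other, beginning with the factor of lowest frequency. This leaves three terms. In each of them, we put the factor with $Q_{>d}$ in $L^2L^2$ and the other two in $L^4L^4$.

\textit{Case 1: $L=N_1$ and $N_2\sim N_3\sim H$.} The operators $B_0^{-1}$ contribute $L^{-1}H^{-1}$. The two terms in which $y_2$ or $y_3$ has high modulation are bounded by
\[ L^{-1}H^{-1}\cdot L^{\frac12}\cdot L^{\frac12}H^{\frac12}=H^{-\frac12}, \]
which is summable over $L\leq H$. In the term where $y_1$ has high modulation, the other factors carry no modulation projection. We sum over $N_2\sim N_3$ at fixed time, and \eqref{b1} and \eqref{b3} give the bound
\[ L^{-1}\int\|Q_{>d}P_Ly_1(t)\|_{L^2}\,\mathfrak s[y_2](t)\,\mathfrak s[y_3](t)\,dt\ls L^{-\frac12}. \]
This is summable over $L$.

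\textit{Case 2: $L=N_3$ and $N_1\sim N_2\sim H$.} The three terms are bounded by
\[ H^{-2}L^{\frac12}\big(H+L^{\frac12}H^{\frac12}\big)\ls H^{-\frac12}, \]
which is again summable. This proves \eqref{trilinear}.

By \eqref{b2} we also have $\|B_0^{-1}y\|_{L^4L^4}\ls\|y\|_S$. Together with \eqref{trilinear}, this gives \eqref{quadratic}.
\end{proof}

\section{Proof of the main theorem}\label{secmain}

We begin with the lower bound for the radiated energy. Let $G_\alpha$, $\Lambda$, $K$ and $q$ be as in Definition \ref{defprofile}.

\begin{l1}[Radiated energy]\label{lemrad}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $T>0$, let $w=(w_\alpha)$ be any $C^1$ function on $[0,T]$, and put $\varrho=\dot w+i\Lambda w-Kw$. Then
\[ 2\pi\int_0^Tq(w)\,dt\leq\Big\|\int_0^Te^{itB}P_c\sum_\alpha w_\alpha G_\alpha\,dt\Big\|_{L^2}^2+\delta\|w\|_{L^2}^2+C_\delta\big(\|\varrho\|_{L^2}+\|w\|_{L^\infty}\big)^2 . \]
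\end{l1}
\begin{proof}
Put $\hat w(\tau)=\int_0^Te^{it\tau}w\,dt$ and $D=\|\varrho\|_{L^2}+\|w\|_{L^\infty}$. By the spectral theorem, the first term on the right equals
\begin{equation}\label{spectral}
\int_m^\infty\Gamma_\tau\Big(\sum_\alpha\hat w_\alpha(\tau)G_\alpha\Big)d\tau .
\end{equation}
Integration by parts gives
\[ \big({-i}(\tau-\Lambda)-K\big)\hat w(\tau)=\hat\varrho(\tau)-e^{iT\tau}w(T)+w(0). \]
The matrix $K$ is nilpotent and preserves each eigenspace of $\Lambda$. On the eigenspace belonging to $\lambda$, the matrix on the left therefore has an inverse of norm at most $C_\kappa|\tau-\lambda|^{-1}$ for $|\tau-\lambda|>\kappa$. Writing $\hat w^{\rm far}_\alpha=\mathbf 1_{\{|\tau-\lambda_\alpha|>\kappa\}}\hat w_\alpha$, we obtain
\[ \|\hat w^{\rm far}\|_{L^2(\R)}\leq C_\kappa D . \]

Take $\kappa$ so small that the intervals $I_\lambda=[\lambda-\kappa,\lambda+\kappa]$, for the distinct values $\lambda$ of the $\lambda_\alpha$, are disjoint, and lie in $(m,\infty)$ when $\lambda>m$. The form $\Gamma_\tau$ is continuous in $\tau>m$ by Proposition \ref{propknown}(i). So for $\lambda>m$ and $\tau\in I_\lambda$,
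\[ \Gamma_\tau\Big(\sum_\alpha\hat w_\alpha G_\alpha\Big)\geq\Gamma_\lambda\Big(\sum_{\lambda_\alpha=\lambda}\hat w_\alpha G_\alpha\Big)-o(1)|\hat w|^2-C|\hat w||\hat w^{\rm far}| , \]
where $o(1)\to0$ as $\kappa\to0$. Since $\Gamma_\tau\geq0$, we may restrict \eqref{spectral} to these intervals. The integral of the first term on the right can be extended from $I_\lambda$ to $\R$ at the cost of $C\|\hat w^{\rm far}\|_{L^2}^2$. Plancherel's theorem now shows that \eqref{spectral} is at least
\[ 2\pi\int_0^Tq(w)\,dt-o(1)\|w\|_{L^2}^2-C_\kappa\big(D\|w\|_{L^2}+D^2\big). \]
Choosing $\kappa$ small and applying Young's inequality gives the claim.
\end{proof}

We turn to the nonlinear equation. For small data, the standard local theory based on Strichartz estimates gives a unique solution in $C(H^1\times L^2)\cap L^p_{\rm loc}L^{2p}$. It conserves the energy
\[ \tfrac12\|\partial_tu\|_{L^2}^2+\tfrac12\|Bu\|_{L^2}^2-\int_{\R^n}\int_0^{u(x)}f(s)\,ds\,dx . \]
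Since $A>0$, the energy is comparable to the squared $H^1\times L^2$ norm near zero. So the solution is global, and
\begin{equation}\label{energy}
\sup_t\|(u,\partial_tu)(t)\|_{H^1\times L^2}+\sup_T\|u\|_{L^p([T,T+1],L^{2p})}\ls\eps .
\end{equation}
By time reversal it suffices to consider $t\geq0$.

Fix any profile and put $\Psi=\cZ\Phi$. The linear part of the map $z\mapsto P_d(\Phi(z),\Psi(z))$ is $z\mapsto\sum_j2(\Re z_j,\omega_j\Im z_j)\varphi_j$, so this map is a diffeomorphism near $0$. Hence there is a unique small $C^1$ function $z(t)$ such that
\[ \eta=u-\Phi(z),\qquad\eta_1=\partial_tu-\Psi(z) \]
lie in the range of $P_c$. We define
\[ y=B\eta+i\eta_1,\qquad\cY(T)=\|\mathbf 1_{[0,T)}y\|_X,\qquad\cW(T)=\|w(z)\|_{L^2(0,T)} . \]
Then $\eta=B^{-1}\Re y$, and \eqref{energy} gives $|z(t)|+\|y(t)\|_{L^2}\ls\eps$ for all $t$.

\begin{p1}[A priori estimates]\label{propapriori}
If $\eps$ is small, then uniformly in $T$,
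\begin{equation}\label{apY}
\cY\ls\|y(0)\|_{L^2}+\cW+\eps\cY+\cY^2+\cY^p .
\end{equation}
If the profile is radiating, then also
\begin{equation}\label{apW}
\cW\ls\eps+\eps\cY+\cY^2+\cY^p .
\end{equation}
Moreover, $\cY(T')\leq\cY(T)+C\eps$ for $T\leq T'\leq T+1$.
\end{p1}
\begin{proof}
Put $e=\dot z-Z(z)$ and $F=f(\Phi+\eta)-f(\Phi)$. With $D$ denoting the real differential in $z$, equation \eqref{nlkg} becomes
\begin{equation}\label{system}
\partial_t\eta=\eta_1-D\Phi\,e,\qquad\partial_t\eta_1=-A\eta+F+R-D\Psi\,e .
\end{equation}
Let $a=f''(0)/2$. From (H2) and the identity $F-f(\eta)=\Phi\eta\int_0^1\!\int_0^1f''(s\Phi+s'\eta)\,ds\,ds'$, we get the pointwise bound
\begin{equation}\label{Fbound}
|F-a\eta^2|\ls|\Phi||\eta|+|\eta|^3+|\eta|^p .
\end{equation}

\textit{The modes.} Applying $P_d$ to \eqref{system} gives $P_dD\Phi\,e=0$ and $P_dD\Psi\,e=P_d(F+R)$. By \eqref{Fbound}, Sobolev's inequality and Lemma \ref{lemweights},
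\[ |\langle F,\varphi_j\rangle|\ls\eps\|\eta\|_{H^1_{-\sigma}}\ls\eps\|y\|_{L^2_{-\sigma}} . \]
Together with \eqref{residual}, this shows that
\begin{equation}\label{ebound}
|e|\ls|w|+\eps\|y\|_{L^2_{-\sigma}} .
\end{equation}
The monomials $w_\alpha$ have degree at least two, so $|Dw|\ls|z|$. By \eqref{wflow} and \eqref{ebound}, the function $w(z(t))$ satisfies
\begin{equation}\label{rhobound}
\|\dot w+i\Lambda w-Kw\|_{L^2(0,T)}\ls\eps(\cW+\cY),\qquad\|w\|_{L^\infty}\ls\eps^2 .
\end{equation}

\textit{The radiation.} Applying $P_c$ to \eqref{system} gives
\begin{equation}\label{yeq}
(i\partial_t-B)y=-P_c\sum_\alpha w_\alpha G_\alpha+P_cg,
\end{equation}
where
\[ g=-F-\Big(R-\sum_\alpha w_\alpha G_\alpha\Big)+P_c\big(D\Psi-iB\,D\Phi\big)e . \]
We claim that on $[0,T]$,
\begin{equation}\label{gbound}
\|g\|_\cN\ls\eps(\cW+\cY)+\cY^2+\cY^p .
\end{equation}
The linear parts of $\Phi$ and $\Psi$ are annihilated by $P_c$, and $B=B^{-1}A$ maps Schwartz functions into $L^2_\sigma$. By \eqref{residual} and \eqref{ebound}, the last two terms of $g$ are thus $O(\eps(\cW+\cY))$ in $L^2L^2_\sigma$.

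By \eqref{Fbound}, $F-a\eta^2$ is a sum of two terms. One is bounded pointwise by $|\Phi||\eta|$, and is $O(\eps\cY)$ in $L^2L^2_\sigma$. The other is bounded by $|\eta|^3+|\eta|^p$, and is $O(\cY^3+\cY^p)$ in $L^1L^2$ by \eqref{strichartz}.

It remains to treat $\eta^2$. Put $\eta_0=B_0^{-1}\Re y$. By Lemma \ref{lemweights} and $H^1\subset L^4$,
\[ \|\eta^2-\eta_0^2\|_{L^2_\sigma}\ls\|\eta-\eta_0\|_{H^1_\sigma}\|\eta+\eta_0\|_{H^1}\ls\eps\|y\|_{L^2_{-\sigma}} . \]
Finally $\|\eta_0^2\|_\cN\ls\cY^2$ by \eqref{quadratic}. This proves \eqref{gbound}.

\textit{Conclusion.} Proposition \ref{proplinear}, \eqref{yeq} and \eqref{gbound} give \eqref{apY}. Next, we integrate \eqref{yeq} and apply Proposition \ref{proplinear} to the contribution of $g$ alone:
\[ \Big\|\int_0^Te^{itB}P_c\sum_\alpha w_\alpha G_\alpha\,dt\Big\|_{L^2}\ls\|y(0)\|_{L^2}+\|y(T)\|_{L^2}+\|g\|_\cN\ls\eps+\|g\|_\cN . \]
Here the bound on $y(T)$ comes from the conservation of energy. If the profile is radiating, then $\cW^2\ls\int_0^Tq(w)\,dt$. Lemma \ref{lemrad} with a small fixed $\delta$, together with \eqref{rhobound} and \eqref{gbound}, yields
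\[ \cW\ls\eps+\eps(\cW+\cY)+\cY^2+\cY^p . \]
Since $\cW(T)$ is finite, \eqref{apW} follows for small $\eps$.

On a time interval of length at most one, the right side of \eqref{yeq} is $O(\eps)$ in $L^1L^2$ by \eqref{energy}. Proposition \ref{proplinear} gives $\|\mathbf 1_{[T,T')}y\|_X\ls\eps$, which implies the last claim.
\end{proof}

We now prove the conclusions of Theorem \ref{mainthm} for any radiating profile, with $k$ as in Definition \ref{defprofile}. By Proposition \ref{propprofile}, this proves the theorem.

Combining \eqref{apY} and \eqref{apW}, we have $\cY\leq C_0(\eps+\cY^2+\cY^p)$ for small $\eps$. Suppose that $\cY(T)\leq2C_0\eps$, as is the case for $T=0$. For $T'\in[T,T+1]$ we then have $\cY(T')\leq(2C_0+C)\eps$, and the inequality improves this to $\cY(T')\leq2C_0\eps$. By induction and \eqref{apW},
\begin{equation}\label{global}
\sup_T\big(\cY(T)+\cW(T)\big)\ls\eps .
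\end{equation}
Since $\|P_d(u,\partial_tu)\|^k\sim|z|^k\ls|w|$, this gives \eqref{modedecay}. The function $|z|^{2k}$ is integrable and has bounded derivative. Hence $z(t)\to0$, and $(\Phi(z),\Psi(z))\to0$ in $H^1\times L^2$.

By \eqref{global}, $e^{itB}y(t)$ has finite quadratic variation on $[0,\infty)$, so it converges to some $y_+\in P_cL^2$. Asymptotic completeness and the invariance principle \cite{RS} provide $y_+^0\in L^2$ with $y(t)-e^{-itB_0}y_+^0\to0$ in $L^2$. In particular $y(t)$ tends weakly to zero. As $\jb x^{-\sigma}B^{-1}$ is compact on $L^2$, Lemma \ref{lemweights} gives
\[ \|\eta-B_0^{-1}\Re y\|_{H^1}\ls\|(B_0-B)B^{-1}y\|_{L^2}\ls\|\jb x^{-\sigma}B^{-1}y\|_{L^2}\to0 . \]
Also $\eta_1=\Im y$. Thus $u$ scatters to $u_+=B_0^{-1}\Re(e^{-itB_0}y_+^0)$. \qed

\section{Higher order and generic golden rules}\label{secgolden}

We first recall the classical description of $\Gamma_\lambda$ in terms of the far field.

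\begin{l1}\label{lemfar}
Let $G$ be a Schwartz function, $\lambda>m$ and $\zeta=\sqrt{\lambda^2-m^2}$. Put $\psi=(A-\lambda^2-i0)^{-1}G$ and $g=G-V\psi$. Then
\[ \Gamma_\lambda(G)=c_\lambda\int_{S^{n-1}}|\hat g(\zeta\theta)|^2d\theta,\qquad c_\lambda>0 . \]
If $\Gamma_\lambda(G)=0$, then $\psi$ is a Schwartz function.
\end{l1}
\begin{proof}
By elliptic regularity, all derivatives of $\psi$ lie in $L^2_{-\sigma}$, so $g$ is a Schwartz function. The resolvent identity gives $\psi=(-\Delta-\zeta^2-i0)^{-1}g$. Since $V$ is real, $\Im\langle\psi,G\rangle=\Im\langle\psi,g\rangle$, which is the stated formula. If $\hat g$ vanishes on the sphere $|\xi|=\zeta$, then $\hat\psi=\hat g/(|\xi|^2-\zeta^2)$ is a Schwartz function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmalt}]
Start with the linear $\Phi$ and $Z$, and consider the degrees $k=2,3,\dots$ in turn. Suppose that $R=O(|z|^k)$. Let $w$ be the family of all monomials of degree $k$, and let $G_\alpha$ be their coefficients in $R$. Then $|w|\sim|z|^k$, and we have a profile with $K=0$. The frequencies $\lambda_\alpha$ are distinct, and none equals $\pm m$ by (H3).

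If $\Gamma_{\lambda_\alpha}(G_\alpha)>0$ for some $\lambda_\alpha>m$, this profile is radiating, and Section \ref{secmain} gives (a). Otherwise, Lemma \ref{lemstep} below removes all terms of degree $k$ from $R$, and we pass to $k+1$.

Suppose that the procedure never stops. Given $\ell$, take the profile of order $k\geq2+\ell/2$, and the solution with data $(\Phi(z_0),\Psi(z_0))$, where $|z_0|=\eps$. Then $y(0)=0$, and for $T\leq\eps^{-\ell}$ we have
\[ \cW(T)\ls\eps^kT^{\frac12}\leq\eps^2 . \]
The induction over unit intervals used for \eqref{global}, now based on \eqref{apY} alone, gives $\cY(T)\ls\eps$. Inserting this into \eqref{apY} gives $\cY(T)\ls\eps^2$. Since $P_c(\Phi,\Psi)=O(|z|^2)$, the bound on $P_c(u,\partial_tu)$ in (b) follows. The conservation of energy then gives the bound on $P_d(u,\partial_tu)$.

Finally, (b) with $\ell>2k-2$ contradicts \eqref{modedecay}, so (a) and (b) exclude each other.
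\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeneric}]
Let $-\kappa_j^2$ be the eigenvalues of $\cH$, so that $\omega_j=\sqrt{m^2-\kappa_j^2}$. As functions of $m$, the quantities $m,\omega_1,\dots,\omega_J$ are analytic and linearly independent. Outside a countable set of masses, (H3) therefore holds and all the numbers $\mu\cdot\omega$ are distinct. Then \eqref{recursion} applies, and it suffices to show that $\Gamma_{\mu\cdot\omega}(G_\mu)>0$ for $\mu\in\cM$.

We use two standard consequences of the compact support of $V$. First, for any $\delta>0$ the resolvent
\[ (\cH-\zeta^2)^{-1}:e^{-\delta|x|}L^2\to e^{\delta|x|}L^2 \]
extends analytically from $\Im\zeta>0$ to a neighborhood of $(0,\infty)$. This follows from the explicit free kernel, the analytic Fredholm theorem and Proposition \ref{propknown}(i). Second, the identity $\varphi_j=-(-\Delta+\kappa_j^2)^{-1}V\varphi_j$ gives, as $r\to\infty$,
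\begin{equation}\label{tail}
\varphi_j(r\theta)=C_jr^{-\frac{n-1}2}e^{-\kappa_jr}\big(b_j(\theta)+o(1)\big),\qquad b_j(\theta)=-\int e^{\kappa_j\theta\cdot x}V\varphi_j\,dx,
\end{equation}
with $C_j>0$ and uniformly in $\theta$. The real analytic function $b_j$ does not vanish identically. Indeed, outside a ball every nonzero spherical harmonic component of $\varphi_j$ decays exactly at the rate in \eqref{tail}. So $b_j\equiv0$ would force $\varphi_j=0$ there, and then everywhere by unique continuation.

\textit{Proof of} (ii). Let $|\mu|\geq2$ and $\varphi^\mu=\prod_j\varphi_j^{\mu_j}$. Choose $\theta$ such that $b_j(\theta)\neq0$ for all $j$. Along this ray, $\varphi^\mu$ behaves like an exponential times $r^{-|\mu|(n-1)/2}$. A nonzero linear combination of the $\varphi_j$ behaves like an exponential times $r^{-(n-1)/2}$. Hence $P_c\varphi^\mu\neq0$.

The real analytic function
\[ \zeta\mapsto\Im\big\langle(\cH-\zeta^2-i0)^{-1}\varphi^\mu,\varphi^\mu\big\rangle,\qquad\zeta>0, \]
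is thus not identically zero, and it has countably many zeros. Moreover, $\zeta^2=(\mu\cdot\omega)^2-m^2$ is a nonconstant analytic function of $m$. After discarding another countable set of masses, we have $\Gamma_{\mu\cdot\omega}(\varphi^\mu)>0$ for all $\mu\in\cM$.

By \eqref{recursion},
\[ G_\mu=\frac{f^{(|\mu|)}(0)}{\mu!}\,\varphi^\mu+G_\mu', \]
where $G_\mu'$ depends only on lower derivatives of $f$ at $0$, and $G_\mu'=0$ if $|\mu|=2$. So $\Gamma_{\mu\cdot\omega}(G_\mu)$ vanishes for at most one value of $f^{(|\mu|)}(0)$. Every $\mu\in\cM$ has $2\leq|\mu|\leq k$, and $k=2$ if $2\omega_1>m$. This proves (ii).

\textit{Proof of} (i). Write $\kappa=\kappa_1$, $\varphi=\varphi_1>0$, $a=f''(0)/2$, and use $s=\omega^2=m^2-\kappa^2$ as the parameter. For fixed $k\geq2$, we have $\cM=\{k\}$ precisely on the interval
\[ I_k=\Big(\frac{\kappa^2}{k^2-1},\,s_k\Big),\qquad s_k=\frac{\kappa^2}{(k-1)^2-1}\in(0,\infty]. \]
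The recursion \eqref{recursion} reads
\begin{equation}\label{recs}
\Phi_j=\big(\cH+\kappa^2-(j^2-1)s\big)^{-1}G_j,\qquad2\leq j<k .
\end{equation}
Let $\psi$ be given by the same formula with $j=k$, and put $\zeta=((k^2-1)s-\kappa^2)^{1/2}$. For real $s$, both are understood as limits from $\Im s>0$, where $\Im\zeta>0$. Fix $\theta$ with $b_1(\theta)\neq0$ and define
\[ h(s)=\int e^{-i\zeta\theta\cdot x}(G_k-V\psi)\,dx . \]
By Lemma \ref{lemfar}, it suffices to show that the zeros of $h$ in $I_k$ are isolated.

Given $s_0\in(0,s_k)$, choose $\delta$ with
\[ \Im\zeta(s_0)<\delta<\big(\kappa^2-((k-1)^2-1)s_0\big)^{\frac12}. \]
Near $s_0$, the resolvents in \eqref{recs} are bounded and analytic on the algebra $\mathcal A_\delta=e^{-\delta\jb x}H^2$. This is clear for $V=0$, and follows in general from the resolvent identity. The algebra contains $\varphi$, so $G_k$ is analytic near $s_0$ with values in $\mathcal A_\delta$.

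Consequently $h$ is analytic in the upper half of a neighborhood of $(0,s_k)$. It continues analytically across $I_k$ and across $(0,\kappa^2/(k^2-1))$. It remains to see that $h\not\equiv0$, and for this we let $s\downarrow0$.

Take $\delta=\frac34\kappa$. On $\mathcal A_\delta$, the resolvent in \eqref{recs} equals $-((j^2-1)s)^{-1}P_d+O(1)$, also for $j=k$. We obtain by induction, writing $\Phi_k$ for $\psi$,
\[ G_j=s^{2-j}\Big(a\varphi^2\sum_{i=1}^{j-1}c_ic_{j-i}+O(s)\Big),\qquad\Phi_j=s^{1-j}\big(c_j\varphi+O(s)\big), \]
where
\[ c_1=1,\qquad c_j=-\frac{a\int\varphi^3\,dx}{j^2-1}\sum_{i=1}^{j-1}c_ic_{j-i}. \]
The terms of order $l\geq3$ in $f$ contribute only $O(s^{l-j})$ to $G_j$. Since $\int\varphi^3>0$, each $c_j$ is a positive multiple of $(-a)^{j-1}$, and so $c_k\neq0$.

Every term of $G_k$ is a product of at least two of the $\Phi_j$. Hence $G_k=O(s^{2-k})$ in $\mathcal A_{2\delta}$, where $2\delta>\kappa$. As $\zeta\to i\kappa$, we conclude that
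\[ s^{k-1}h(s)\to c_kb_1(\theta)\neq0 . \]
Thus $h$ has countably many zeros in $I_k$. Taking the union over $k$ proves (i).
\end{proof}

\appendix

\section{Construction of the profile}\label{secprofile}

In this appendix we prove Proposition \ref{propprofile}. We only consider vector fields for which $Z_j$ consists of monomials of frequency $\omega_j$. Then $\cZ$ preserves frequencies. We denote by $R_{\mu\nu}$ the Taylor coefficient of $z^\mu\bar z^\nu$ in $R=f(\Phi)-A\Phi-\cZ^2\Phi$. It is a Schwartz function, and $R_{\nu\mu}=\overline{R_{\mu\nu}}$. The terms of degree one in $R$ vanish.

\begin{l1}\label{lemstep}
Let $z^\mu\bar z^\nu$ have degree $l\geq2$ and frequency $\lambda\geq0$. Suppose that $\lambda<m$, or that $\lambda>m$ and $\Gamma_\lambda(R_{\mu\nu})=0$. By adding to $\Phi$ and $Z$ multiples of this monomial and its conjugate, we can achieve $R_{\mu\nu}=R_{\nu\mu}=0$ without changing any other coefficient of $R$ of degree at most $l$.
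\end{l1}
\begin{proof}
Add $z^\mu\bar z^\nu\Phi_{\mu\nu}$ to $\Phi$, together with its conjugate if $\mu\neq\nu$. For those $j$ with $\omega_j=\lambda$, add $\gamma_jz^\mu\bar z^\nu$ to $Z_j$.

Since $f$ vanishes to second order, $f(\Phi)$ is unchanged up to degree $l$. Up to the same degree, the change of $Z$ adds $-2i\omega_j\gamma_jz^\mu\bar z^\nu$ to $\cZ^2z_j$. So $R_{\mu\nu}$ is replaced by
\[ R_{\mu\nu}-(A-\lambda^2)\Phi_{\mu\nu}+2i\lambda\sum_{\omega_j=\lambda}\gamma_j\varphi_j , \]
$R_{\nu\mu}$ is replaced by the conjugate, and nothing else changes up to degree $l$.

If $\lambda<m$, we choose the $\gamma_j$ to cancel the component of $R_{\mu\nu}$ in $\ker(A-\lambda^2)$. This kernel is trivial for $\lambda=0$. We then solve for $\Phi_{\mu\nu}$ orthogonal to the kernel. The solution is a Schwartz function because $\lambda^2$ lies below the essential spectrum, and it is real if $\mu=\nu$. If $\lambda>m$, Lemma \ref{lemfar} provides a Schwartz solution.
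\end{proof}

\begin{proof}[Proof of Proposition \ref{propprofile}]
Call $z^\mu\bar z^\nu$ \textit{bound} if $\mu\cdot\omega<m$ and $\nu\cdot\omega<m$. There are finitely many bound monomials, and their frequencies lie in $(-m,m)$. Starting from the linear $\Phi$ and $Z$, we apply Lemma \ref{lemstep} to all bound monomials of degree at least two, in order of increasing degree. Afterwards, no bound monomial occurs in $R$.

Let $w=(z^\mu,\bar z^\mu)_{\mu\in\cM}$. For each $j$, the set $\cM$ contains $k_je_j$, where $k_j\leq k$ is the least integer with $k_j\omega_j>m$. Hence $|w|\gtrsim|z|^k$. By (H3), a monomial which is not bound is divisible by a member of $w$. It is therefore either a member of $w$, or $O(|z||w|)$. The Taylor remainder of $R$ of order $k+1$ is $O(|z|^{k+1})=O(|z||w|)$ in $L^2_\sigma$. This proves \eqref{residual}, with
\[ G_\mu:=R_{\mu0},\qquad\mu\in\cM, \]
as the coefficient of $z^\mu$.

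Next, $\cZ w_\alpha+i\lambda_\alpha w_\alpha$ consists of monomials of frequency $\lambda_\alpha$ whose degree exceeds that of $w_\alpha$. They are not bound, because $|\lambda_\alpha|>m$. Those which belong to $w$ define the matrix $K$, and the others are $O(|z||w|)$. The matrix $K$ preserves frequencies and raises degrees, so it commutes with $\Lambda$ and is nilpotent. This proves \eqref{wflow}.

It remains to check \eqref{recursion} when no $\omega_j$ is a sum of two or more internal frequencies. In that case every nonlinear monomial in $Z_j$, and every monomial in $\bar Z_j$, contains a conjugated variable. Modulo monomials containing such a variable, $\cZ$ therefore acts on $z^\mu$ as multiplication by $-i\mu\cdot\omega$. The coefficient of $z^\mu$ in $R$ is then
\[ [z^\mu]f(\Phi)-\big(A-(\mu\cdot\omega)^2\big)\Phi_{\mu0}. \]
It vanishes for $\mu\cdot\omega<m$, while $\Phi_{\mu0}=0$ for $\mu\cdot\omega>m$. This is \eqref{recursion}, with $\Phi_\mu=\Phi_{\mu0}$.
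\end{proof}

\begin{thebibliography}{CMS}

\bibitem[Ag]{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 151--218.

\bibitem[BC]{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. \textbf{133} (2011), 1421--1468.

\bibitem[CM]{CM} S. Cuccagna and M. Maeda, \emph{Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation}, Ann. PDE \textbf{7} (2021).

\bibitem[CMS]{CMS} S. Cuccagna, M. Maeda and S. Scrobogna, \emph{Small energy stabilization for 1D nonlinear Klein Gordon equations}, J. Differential Equations \textbf{350} (2023), 52--88.

\bibitem[DF]{DF} J.-M. Delort and D. Fang, \emph{Almost global existence for solutions of semilinear Klein-Gordon equations with small weakly decaying Cauchy data}, Comm. Partial Differential Equations \textbf{25} (2000), 2119--2169.

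\bibitem[HHK]{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941; erratum, \textbf{27} (2010), 971--972.

\bibitem[HY]{HY} F. Hou and H. Yin, \emph{Long time solutions of quasilinear Klein-Gordon equations with small weakly decaying initial data}, arXiv:2302.10384.

\bibitem[JK]{JK} A. Jensen and T. Kato, \emph{Spectral properties of Schr\"odinger operators and time-decay of the wave functions}, Duke Math. J. \textbf{46} (1979), 583--611.

\bibitem[JN]{JN} A. Jensen and G. Nenciu, \emph{A unified approach to resolvent expansions at thresholds}, Rev. Math. Phys. \textbf{13} (2001), 717--754.

\bibitem[JY]{JY} A. Jensen and K. Yajima, \emph{A remark on $L^p$-boundedness of wave operators for two dimensional Schr\"odinger operators}, Comm. Math. Phys. \textbf{225} (2002), 633--637.

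\bibitem[Ka]{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

\bibitem[Kl]{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. \textbf{38} (1985), 631--641.

\bibitem[KK]{KK} A. Komech and A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein-Gordon field}, Arch. Ration. Mech. Anal. \textbf{185} (2007), 105--142.

\bibitem[KMM]{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. \textbf{30} (2017), 769--798.

\bibitem[LP]{LP} T. L\'eger and F. Pusateri, \emph{Internal modes and radiation damping for quadratic Klein-Gordon in 3D}, arXiv:2112.13163.

\bibitem[LLY]{LLY} Z. Lei, J. Liu and Z. Yang, \emph{Energy transfer and radiation in Hamiltonian nonlinear Klein-Gordon equations: general case}, preprint, 2023.

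\bibitem[OTT]{OTT} T. Ozawa, K. Tsutaya and Y. Tsutsumi, \emph{Global existence and asymptotic behavior of solutions for the Klein-Gordon equations with quadratic nonlinearity in two space dimensions}, Math. Z. \textbf{222} (1996), 341--362.

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics III: Scattering theory}, Academic Press, 1979.

\bibitem[RoS]{RoS} I. Rodnianski and W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. \textbf{155} (2004), 451--513.

\bibitem[Schl]{Schl} W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in dimension two}, Comm. Math. Phys. \textbf{257} (2005), 87--117.

\bibitem[Sc]{Sc} T. Schottdorf, \emph{Global existence without decay for quadratic Klein-Gordon equations}, arXiv:1209.1518.

\bibitem[Sh]{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 685--696.

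\bibitem[Si]{Si} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. \textbf{153} (1993), 297--320.

\bibitem[SW]{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. \textbf{136} (1999), 9--74.

\bibitem[Y1]{Y1} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan \textbf{47} (1995), 551--581.

\bibitem[Y2]{Y2} K. Yajima, \emph{$L^p$-boundedness of wave operators for two dimensional Schr\"odinger operators}, Comm. Math. Phys. \textbf{208} (1999), 125--152.

\end{thebibliography}

\end{document}
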